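\documentclass[10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\bS}{\mathbf S}
\newcommand{\ch}{\mathsf c}
\newcommand{\sh}{\mathsf s}
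\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[The Gross--Pitaevskii limit in $H^{1/2}$]
{DERIVATION OF THE GROSS--PITAEVSKII EQUATION AND OF ITS QUANTUM FLUCTUATIONS IN THE CRITICAL SPACE $H^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gross--Pitaevskii, many-body Schr\"odinger dynamics, critical regularity}
\subjclass[2020]{35Q55, 81V70}

\begin{abstract}
We derive the Gross--Pitaevskii equation on $\R^3$ from the dynamics of $N$ bosons with interaction $N^2V(N(x-y))$, for every initial condensate in the scaling-critical space $H^{1/2}$. The potential is radial and repulsive, of any size, and the energy may be infinite. The many-body wave function is approximated in norm by a condensate and a Bogoliubov transformation, uniformly on every time interval, finite or not, on which the condensate has finite Strichartz norm. The proof combines a sharp estimate of X.~Huang for Schr\"odinger equations forced on the diagonal with a global smoothing estimate for $n$ particles whose constant is at most $e^{Cn^5}$.
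\end{abstract}

\maketitle

\section{Introduction}

In the Gross--Pitaevskii regime, a gas of $N$ bosons in $\R^3$ evolves by
\begin{equation}\label{Nbody}
i\partial_t\psi_N=H_N\psi_N,\qquad H_N=-\sum_j\Delta_{x_j}+\sum_{j<l}N^2V(N(x_j-x_l)).
\end{equation}
If $\psi_N(0)=\phi_0^{\otimes N}$, one expects almost all particles to remain in a single state $\phi(t)$, which solves
\begin{equation}\label{GP}
i\partial_t\phi=-\Delta\phi+g|\phi|^2\phi,\qquad \phi(0)=\phi_0.
\end{equation}
Here $g=\int Vf$ is $8\pi$ times the scattering length, where $(-2\Delta+V)f=0$ and $f\to1$ at infinity. Equation \eqref{GP} is locally well posed in $H^{1/2}$ \cite{CW} and ill posed in $H^s$ for $s<\frac12$ \cite{CCT}. Our aim is to derive it from \eqref{Nbody} for all data in $H^{1/2}$.

The first derivation is due to Erd\H os, Schlein and Yau \cite{ESY1,ESY2}, for $\phi_0\in H^1$ and bounded energy per particle. Rates of convergence for smoother data were obtained in \cite{Pi,BOS,BS}. For the softer potentials $N^{3\beta-1}V(N^\beta x)$ with $\beta<\frac25$, Chen and Holmer \cite{CH} proved a rate in $H^1$. Uniqueness for the limiting hierarchy is known below $H^1$ \cite{HTX}. However, all the derivations just listed control the $N$-body solution through its energy, and this is not available for rougher data.

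To approximate $\psi_N$ in norm one must also follow the pairs of particles that leave the condensate. See \cite{He,GV,GMM,LNS} for the mean-field case and \cite{BCS,BNNS} for $\beta<1$. For \eqref{Nbody}, Caraci, Oldenburg and Schlein \cite{COS} proved a norm approximation with error $N^{-1/8}e^{ce^{ct}}$, for $\phi_0\in H^6$ and initial states that already contain the short-range correlations. The related Hartree--Fock--Bogoliubov equations were estimated uniformly in $N$ in \cite{CDGMZ} for $\beta<1$, using slightly more than half a derivative. Huang \cite{Hu} treated $\beta=1$ for small potentials, using exactly half a derivative. These two papers concern the effective equations and do not compare them with \eqref{Nbody}.

We work in the bosonic Fock space $\cF$ over $L^2(\R^3)$, with vacuum $\Omega$, number operator $\cN$ and fields $a_x,a_x^*$. The operator $H_N$ acts on each $n$-particle sector by the formula in \eqref{Nbody}. The Weyl operator $W(v)=e^{a^*(v)-a(v)}$ satisfies $W(v)^*a_xW(v)=a_x+v(x)$.

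We assume throughout that
\begin{equation}\label{V}
V\in C_c^\infty(\R^3)\text{ is radial},\qquad V\ge0,\qquad \partial_rV\le0.
\end{equation}
Let $I=[0,T]$ or $I=[0,\infty)$, and let $\phi\in C(I;L^2)$ be a solution of \eqref{GP} such that
\begin{equation}\label{hyp}
\phi_0\in H^{1/2}(\R^3),\qquad \|\phi\|_{L^4(I;L^6(\R^3))}<\infty.
\end{equation}
For every $\phi_0\in H^{1/2}$ this holds whenever $T$ is smaller than the maximal existence time \cite{CW}. It holds on $[0,\infty)$ if the solution scatters. This is the case for small data, for solutions bounded in $\dot H^{1/2}$ \cite{KM}, and for all $\phi_0\in H^s$ with $s>\frac12$ \cite{SZ}.

The fluctuations are governed by the linearized equation
\begin{equation}\label{lin}
i\partial_tv=-\Delta v+2g|\phi|^2v+g\phi^2\bar v,
\end{equation}
whose solution we write as $v(t)=\ch(t)v(0)+\sh(t)\overline{v(0)}$. We will see that $\sh(t)$ is Hilbert--Schmidt. By Shale's theorem \cite{Sh} there is then a unitary $\cU(t)$ on $\cF$, unique up to a phase, with
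\[
\cU(t)^*a_x\,\cU(t)=\int\big(\ch(t,x,y)a_y+\sh(t,x,y)a_y^*\big)\,dy .
\]
It does not depend on $N$. Our main result is the following.

\begin{theorem}\label{main1}
Assume \eqref{V} and \eqref{hyp}. There are real phases $\theta_N(t)$ such that, for every $\chi\in\cF$,
\[
\lim_{N\to\infty}\ \sup_{t\in I}\big\|e^{-itH_N}W(\sqrt N\phi_0)\chi-e^{i\theta_N(t)}W(\sqrt N\phi(t))\,\cU(t)\chi\big\|=0 .
\]
\end{theorem}

There is also a version with exactly $N$ particles. Let $P_N$ be the projection onto the $N$-particle sector. For $\|\phi\|_2=1$ set
\[
\Pi_N(\phi)=d_NP_NW(\sqrt N\phi),\qquad d_N=(e^NN!/N^N)^{1/2}\sim(2\pi N)^{1/4},
\]
so that $\Pi_N(\phi)\Omega=\phi^{\otimes N}$.

\begin{theorem}\label{main2}
Assume in addition that $\|\phi_0\|_2=1$. Then, for every $\chi\in D(\cN^{1/2})$,
\[
\lim_{N\to\infty}\ \sup_{t\in I}\big\|e^{-itH_N}\Pi_N(\phi_0)\chi-e^{i\theta_N(t)}\Pi_N(\phi(t))\,\cU(t)\chi\big\|_{L^2(\R^{3N})}=0 .
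\]
\end{theorem}

\begin{corollary}\label{main3}
Under the assumptions of Theorem \ref{main2}, let $\psi_N(0)=\phi_0^{\otimes N}$. More generally, let $\psi_N(0)$ be unit vectors with
\[
\psi_N(0)=\sum_{n=0}^N\frac{a^*(\phi_0)^{N-n}}{\sqrt{(N-n)!}}\,\chi_n+o(1)
\]
in norm, for a fixed $\chi=(\chi_n)$ in the Fock space over $\{\phi_0\}^\perp$. Then the $j$-particle density matrices of $\psi_N(t)$ satisfy, for every $j$,
\[
\lim_{N\to\infty}\ \sup_{t\in I}\ \operatorname{tr}\big|\gamma_N^{(j)}(t)-|\phi(t)\ra\la\phi(t)|^{\otimes j}\big|=0 .
\]
\end{corollary}

\begin{remark}
The interaction and the data are both at the critical scaling. Condensation is obtained in $H^{1/2}$ instead of $H^1$, and the norm approximation in $H^{1/2}$ instead of $H^6$. No correlations are imposed on the initial state, and the time interval may be infinite. On the other hand, \cite{ESY2,COS} do not need $V$ to be monotone, and \cite{ESY2} allows general condensed states of bounded energy per particle. We obtain no rate; Section 8 shows that there is none depending only on $\|\phi_0\|_{H^{1/2}}$.
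\end{remark}

Two difficulties have to be overcome. First, the pair excitation kernel solves, to leading order,
\[
(i\partial_t+\Delta_x+\Delta_y)k=g\,\delta(x-y)\phi(t,x)^2 .
\]
The key idea of \cite{Hu}, which builds on \cite{CDGMZ}, is that such a source is controlled without loss in the norms $L^p_tL^q_xL^2_y$ if it has a quarter of a derivative in time and half a derivative along the diagonal. This is exactly the regularity of $\phi^2$ under \eqref{hyp}. It allows us to remove the pairs from the many-body equation at a cost which is scale invariant.

Second, what remains is a hierarchy that couples the sector with $n$ excitations to those with up to $n+4$. In $H^{1/2}$ the coupling gains no power of $N$, so the hierarchy cannot be truncated by a finite expansion. We close it by showing that certain space-time norms $\Sigma_n$ of the exact solution obey the sublinear inequality
\[
\Sigma_n\le e^{C(n+1)^5}\,\Sigma_{n+4}^{2/3}.
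\]
This bounds every $\Sigma_n$ uniformly in $N$. The inequality uses unitarity in place of the energy, and it needs an $n$-body smoothing estimate with a controlled constant.

Section 2 states the two linear estimates, which are proved in Sections 3 and 4. Section 5 treats the condensate and the pair functions, and Section 6 the hierarchy. The main results are proved in Section 7, and Section 8 contains two remarks.

\section{Notation and statement of the main linear estimates}

Implicit constants may depend on $V$ and $\phi$, but never on $N$, on the number $n$ of particles, or on the subinterval $J$. The symbol $o(1)$ refers to $N\to\infty$. Inner products are antilinear in the first argument.

Recall that $0\le f\le1$, and that $\omega=1-f=(8\pi|x|)^{-1}*(Vf)$ is a multiple of $|x|^{-1}$ outside the support of $V$. Put
\[
f_N=f(N\cdot),\quad \omega_N=\omega(N\cdot),\quad \sigma=N\sqrt{V(N\cdot)/2},\quad w_N=N^3(Vf)(N\cdot).
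\]
Then
\begin{equation}\label{scat}
w_N=2N\sigma^2f_N=-2N\Delta\omega_N,\quad \int w_N=g,\quad \|\sigma\|_2\ls N^{-1/2},\quad\|\sigma\|_3\ls1 .
\end{equation}
For $x,y\in\R^3$ write $z=x-y$ and $X=(x+y)/2$. The functions above are evaluated at $z$ unless stated otherwise. Let
\[
\bS=i\partial_t+\Delta_x+\Delta_y=i\partial_t+2\Delta_z+\tfrac12\Delta_X,\qquad \bS_\pm=i\partial_t+\Delta_x-\Delta_y .
\]
For a pair $\alpha=(j,l)$ of particles, let $z_\alpha=x_j-x_l$ and $\sigma_\alpha=\sigma(z_\alpha)$. For a function $u$ on $J\times\R^{3n}$ define
\begin{align*}
\|u\|_{\cS(J)}&=\|u\|_{L^\infty_tL^2}+\max_j\|u\|_{L^4_tL^3_{x_j}L^2},\\
\|u\|_{\cX(J)}&=\|u\|_{\cS(J)}+\max_\alpha\|\sigma_\alpha u\|_{L^2_tL^2},
\end{align*}
where the innermost $L^2$ norm is taken in all remaining variables. Let $\cS'(J)$ be the sum over $j$ of the spaces $L^{4/3}_tL^{3/2}_{x_j}L^2$. Finally, if $G(t,X)$ has Fourier transform $\hat G(\tau,P)$, set
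\[
\|G\|_*=\|\lambda^{1/2}\hat G\|_{L^2},\qquad \lambda=(1+|\tau|+|P|^2)^{1/2}.
\]

\begin{theorem}\label{diag}
Let $\|G\|_*<\infty$, and let $k^0$ and $k_N^0$ be the solutions with zero initial data of
\[
\bS k^0=\delta(z)G(t,X),\qquad \bS k^0_N=w_N(z)G(t,X).
\]
Then, on $[0,\infty)$, we have $\|k^0\|_{\cS}\ls\|G\|_*$, $k_N^0\to gk^0$ in $\cS$, and
\begin{equation}\label{diag2}
\big\|\sigma\big(k^0_N+N\omega_NG(t,X)\big)\big\|_{L^2_tL^2}\to0 .
\end{equation}
\end{theorem}

The first bound is a case of the main estimate in \cite[Section 3]{Hu}. We reprove it, because \eqref{diag2} comes from the same decomposition.

\begin{theorem}\label{nbody}
Assume \eqref{V}. Let $n\ge1$, $t_0\in J$, and
\[
(i\partial_t-H_N)u=F+\sum_\alpha\sigma_\alpha Q_\alpha\qquad\text{on }J\times\R^{3n}.
\]
Then, with $C$ depending only on $V$,
\[
\|u\|_{\cX(J)}\le e^{Cn^5}\Big(\|u(t_0)\|_2+\|F\|_{\cS'(J)}+\sum_\alpha\|Q_\alpha\|_{L^2_tL^2}\Big).
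\]
\end{theorem}

\begin{remark}
For potentials that are small in terms of $n$, such estimates go back to Iorio and O'Carroll \cite{IO} and Hong \cite{Ho}. They are not enough here, since we need all $n$ for one fixed $V$.
\end{remark}

\section{Preliminary estimates for the free Schr\"odinger equation}

The following lemma is standard; compare \cite{Ho,CGMZ}.

\begin{lemma}\label{free}
Let $(i\partial_t+\Delta)u=F_1+F_2+|z_\alpha|^{-1}Q$ on $J\times\R^{3n}$. Then
\[
\|u\|_{\cS}\ls\|u(t_0)\|_2+\|F_1\|_{L^1L^2}+\|F_2\|_{\cS'}+\|Q\|_{L^2L^2}.
\]
The same bound holds for $\||z_\alpha|^{-1}u\|_{L^2L^2}$. If $J=[t_0,\infty)$, then $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\infty$. For $Q=0$, the bound in $\cS$ also holds for $\bS_\pm$.
\end{lemma}

\begin{proof}
The flow in the variables that carry the $L^2$ norm is unitary and can be factored out. The homogeneous bounds then reduce, by Minkowski's inequality, to the Strichartz estimate in $\R^3$ and to the estimate $\sup_{\operatorname{Im}\varsigma\neq0}\||z|^{-1}(-\Delta-\varsigma)^{-1}|z|^{-1}\|<\infty$ of \cite{KY}. The latter also gives the bound from $Q$ to $|z_\alpha|^{-1}u$. In all other inhomogeneous bounds the time exponent of the source is smaller than that of the solution, so they follow from duality and the Christ--Kiselev lemma \cite{CK}. The limit exists by the dual homogeneous bounds.
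\end{proof}

\begin{proof}[Proof of Theorem \ref{diag}]
As in \cite{Hu}, we separate an elliptic part from a dispersive one. Let $Y_\lambda(z)=e^{-\lambda|z|}/(8\pi|z|)$, so that $(-2\Delta+2\lambda^2)Y_\lambda=\delta$. Define $k^e$ through its Fourier transform in $(t,X)$, in which $i\partial_t$ becomes $\tau$:
\[
\hat k^e(\tau,P,z)=-Y_\lambda(z)\hat G(\tau,P).
\]
Since $\la Y_\lambda,Y_{\lambda'}\ra=C/(\lambda+\lambda')$,
\[
\|k^e(t)\|_2^2\ls\iiint\frac{|\hat G(\tau,P)||\hat G(\tau',P)|}{|\tau|^{1/2}+|\tau'|^{1/2}}\,d\tau\,d\tau'\,dP\ls\||\tau|^{1/4}\hat G\|_2^2 .
\]
The last step is Schur's test with the function $|\tau|^{-1/2}$. By density, $k^e$ is continuous in $t$ with values in $L^2$ and vanishes at infinity. Also $\|\nabla_Xk^e\|_{L^2L^2}\ls\|G\|_*$. Minkowski's and Sobolev's inequalities give the Sobolev estimate at an angle of \cite{CDGMZ},
\[
\|k^e\|_{L^6_xL^2_y}+\|k^e\|_{L^6_yL^2_x}\le2\|k^e\|_{L^2_zL^6_X}\ls\|\nabla_Xk^e\|_2 .
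\]
By H\"older's inequality, $\|k^e\|_\cS\ls\|G\|_*$.

Next, $\bS k^e=\delta(z)G-F$, where $\hat F=(2\lambda^2+\tau-|P|^2/2)Y_\lambda\hat G$. Since $\||z|Y_\lambda\|_2\ls\lambda^{-3/2}$, we have $\||z|F\|_{L^2L^2}\ls\|G\|_*$. Thus $k^0=k^e+k^d$, where $\bS k^d=F$ and $k^d(0)=-k^e(0)$. By Lemma \ref{free},
\[
\|k^d\|_\cS+\||z|^{-1}k^d\|_{L^2L^2}\ls\|G\|_* .
\]

We have $k_N^0=w_N*k^0$, with convolution in $z$. The families $k^e(t)$ and $e^{-it\Delta}k^d(t)$ are precompact in $L^2$. Hence the translates of $k^0$ depend continuously on the translation in $\cS$, and $k_N^0\to gk^0$.

For \eqref{diag2}, note that $N\omega_N=w_N*Y_0$ and $0\le w_N*(Y_0-Y_\lambda)\ls\min(\lambda,N)$. By dominated convergence,
\[
\|\sigma(w_N*k^e+N\omega_NG)\|_{L^2L^2}\ls\big\|\min(1,\lambda/N)^{1/2}\lambda^{1/2}\hat G\big\|_2\to0 .
\]
Since $\sigma$ and $w_N$ are supported in $|z|\ls1/N$, we also have
\[
\|\sigma\,w_N*k^d\|_{L^2L^2}\ls\big\|1_{|z|\le C/N}|z|^{-1}k^d\big\|_{L^2L^2}\to0 .\qedhere
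\]
\end{proof}

We will use one more elementary estimate.

\begin{lemma}\label{young}
For functions $\mu,\varrho$ on $J\times\R^3$,
\[
\|\sigma(x-y)\mu(t,x)\varrho(t,y)\|_{L^2L^2}\ls\min\big(\|\mu\|_{L^4L^3},\,N^{-1/2}\|\mu\|_{L^4L^6}\big)\|\varrho\|_{L^4L^3}.
\]
If $\mu=\mu_N$ converges in $L^4L^3$, the left side is at most $o(1)\|\varrho\|_{L^4L^3}$.
\end{lemma}

\begin{proof}
Use Young's inequality and \eqref{scat}. For the last claim, approximate the limit of $\mu_N$ in $L^4L^3$ by a function in $L^4L^6$.
\end{proof}

\section{Proof of Theorem \ref{nbody}}

The case $n=1$ is Lemma \ref{free}, so let $n\ge2$. By scaling we may take $N=1$. We may also assume that $J=[0,T']$ is bounded, that $t_0=0$, and that the data are Schwartz functions. Write $H=H_1$, $V_\alpha=V(z_\alpha)=2\sigma_\alpha^2$ and $\rho_\alpha=\la z_\alpha\ra^{-4}$.

We may assume that $F=0$. Indeed, the free solution $u^0$ with source $F$ and zero data is controlled in $\cX$ by Lemma \ref{free}. Subtracting it replaces $F$ by $\sum\sigma_\alpha(2\sigma_\alpha u^0)$. Set
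\[
q=\sum_\alpha\|Q_\alpha\|_{L^2L^2},\qquad S=\max_\alpha\|\rho_\alpha u\|_{L^2L^2}<\infty,\qquad E=\|u(0)\|_2^2+Sq .
\]
The energy identity gives $\|u\|_{L^\infty L^2}^2\ls E$. By Lemma \ref{free}, with the potential treated as a source, it suffices to prove
\begin{equation}\label{goal}
S^2\le e^{Cn^5}E .
\end{equation}

We use an interaction Morawetz argument \cite{CKSTT,CGMZ}; the sign of the three-particle terms goes back to Lavine \cite{La}. The usual multiplier is unbounded on $L^2$. We therefore cut it off in each relative momentum, at a logarithmically slow rate.

\medskip\noindent\textbf{Step 1: multipliers.}
For $\alpha=(j,l)$, let $D_\alpha=\frac1{2i}(\nabla_{x_j}-\nabla_{x_l})$. With $\nu(z)=z/\la z\ra$, define
\[
A_\alpha=\nu(z_\alpha)\cdot D_\alpha+D_\alpha\cdot\nu(z_\alpha)=2D_\alpha\cdot\nu(z_\alpha)+i(\operatorname{div}\nu)(z_\alpha).
\]
We have $\nabla\nu\ge\la z\ra^{-3}$ and $-\Delta^2\la z\ra=15\la z\ra^{-7}$. Hence, for any real multiplier $b=b(D_\alpha)$,
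\begin{equation}\label{pos}
\begin{aligned}
i[-\Delta,bA_\alpha b]&=2b\big(4D_\alpha\cdot\nabla\nu(z_\alpha)D_\alpha+15\la z_\alpha\ra^{-7}\big)b\\
&\ge b\big(D_\alpha\cdot\rho_\alpha^2D_\alpha+\rho_\alpha^2\big)b .
\end{aligned}
\end{equation}

For an operator $B$, let $\tn B$ be the largest of the operator norms of $B$ and of its iterated commutators, up to order four, with the components of any one $z_\alpha$. The Leibniz rule and duality give
\begin{equation}\label{wt}
\|\rho_\alpha^{\pm1}Bv\|_2\ls\tn B\,\|\rho_\alpha^{\pm1}v\|_2 .
\end{equation}
For a Fourier multiplier, $\tn B$ is bounded by the $C^4$ norm of the symbol. For a multiplication operator it is the sup norm.

\medskip\noindent\textbf{Step 2: half a derivative.}
Let $S_1=\max_\alpha\|\rho_\alpha\la D_\alpha\ra^{1/2}u\|_{L^2L^2}$, so that $S\ls S_1$. Take $b=\la D_\alpha\ra^{-1/2}$. Then $B=bA_\alpha b$ is a pseudodifferential operator of order zero in $z_\alpha$, and $\tn B\ls1$. Differentiate $\la u,Bu\ra$ in time, and treat the potential as a source. By \eqref{pos} and \eqref{wt},
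\[
\|\rho_\alpha D_\alpha bu\|_{L^2L^2}^2+\|\rho_\alpha bu\|_{L^2L^2}^2\ls E+n^2S^2 .
\]
Since $\la D\ra^{1/2}=\la D\ra^{-1}b+\la D\ra^{-1}D\cdot Db$, another use of \eqref{wt} gives
\begin{equation}\label{half}
S_1^2\ls E+n^2S^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: the slow cutoff.}
Fix a smooth real function $\kappa_0$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $M\ge1$, put
\[
m(\xi)=\kappa_0(M^{-1}\log\la\xi\ra),\qquad m_\alpha=m(D_\alpha),\qquad B=\sum_\alpha m_\alpha A_\alpha m_\alpha .
\]
Then $\tn B\ls n^2e^{2M}$. Moreover, for $|\gamma|\ge1$,
\[
|\partial^\gamma m(\xi)|\ls M^{-1}\la\xi\ra^{-1},\qquad |m(\xi)-m(\xi')|\ls M^{-1}\log(2\la\xi-\xi'\ra).
\]
We examine the commutator of $B$ with one potential, say $V_{12}$. Since $D_{1j}-D_{2j}=D_{12}$ for $j\ge3$, these bounds and \eqref{wt} imply
\begin{equation}\label{swap}
\|\rho_{12}(m_{1j}-m_{2j})u\|_2+\|\rho_{12}(1-m_{12})u\|_2\ls M^{-1}\|\rho_{12}\la D_{12}\ra^{1/2}u\|_2 .
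\end{equation}
Only the $O(n)$ pairs $\alpha$ that meet $\{1,2\}$ contribute to the commutator. For these,
\begin{equation}\label{comm}
i[V_{12},m_\alpha A_\alpha m_\alpha]=m_\alpha\,i[V_{12},A_\alpha]\,m_\alpha+\big(i[V_{12},m_\alpha]A_\alpha m_\alpha+\mathrm{h.c.}\big).
\end{equation}

Let $R=[V_{12},m_\alpha]\,\ell(D_\alpha)$, where $\ell(\xi)$ is $1$ or a component of $\xi$. Write $V$ as a Fourier integral. Then $R$ is the integral, against $\hat V(\eta)e^{i\eta\cdot z_{12}}$, of the multipliers
\[
\big(m(D_\alpha)-m(D_\alpha+c\eta)\big)\ell(D_\alpha)
\]
for some $|c|\le1$. Their symbols have $C^4$ norm $O(M^{-1}\la\eta\ra^2)$, so $\tn R\ls M^{-1}$. Let $\chi_0(z_{12})$ be a compactly supported cutoff equal to $1$ near the support of $V$. Then $R=\chi_0R+(1-\chi_0)R\chi_0$, and \eqref{wt} gives $\|\rho_{12}^{-1}Rv\|_2\ls M^{-1}\|\rho_{12}v\|_2$. Therefore the last term in \eqref{comm} has expectation $O(M^{-1}\|\rho_{12}u\|_2^2)$.

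For the first term in \eqref{comm}, we compute
\begin{gather*}
i[V_{12},A_{12}]=-2\nu(z_{12})\cdot\nabla V(z_{12})\ge0,\\
i[V_{12},A_{1j}+A_{2j}]=-\big(\nu(z_{1j})-\nu(z_{2j})\big)\cdot\nabla V(z_{12})\ge0 .
\end{gather*}
The second sign holds because $\nu$ is the gradient of a convex function and $-\nabla V(z_{12})$ is a nonnegative multiple of $z_{12}=z_{1j}-z_{2j}$. Each of $i[V_{12},A_{1j}]$ and $i[V_{12},A_{2j}]$ is a function bounded by $C\rho_{12}^2$. We may therefore replace $m_{2j}$ by $m_{1j}$, with an error controlled by \eqref{swap}, and then use this sign. Summing over all potentials,
\[
\int_J\Big\la u,i\Big[\sum_\alpha V_\alpha,B\Big]u\Big\ra\,dt\ge-Cn^3M^{-1}S_1^2 .
\]

\medskip\noindent\textbf{Step 4: conclusion.}
Differentiate $\la u,Bu\ra$ and use \eqref{pos}, \eqref{wt} and the last bound. We get
\[
\sum_\alpha\|\rho_\alpha m_\alpha u\|_{L^2L^2}^2\ls n^2e^{2M}E+n^3M^{-1}S_1^2 .
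\]
By \eqref{swap} and \eqref{half}, this yields $S^2\ls n^3e^{2M}E+n^5M^{-1}S^2$. Choosing $M$ to be a large multiple of $n^5$ proves \eqref{goal}.\qed

\section{Estimates for the condensate and the pair functions}

\begin{lemma}\label{cond}
Under \eqref{hyp}, the mass $\|\phi(t)\|_2$ is constant, $\phi\in\cS(I)$, and
\begin{equation}\label{mod}
\|\phi(t,x+z)-\phi(t,x)\|_{\cS(I)}=o(|z|^{1/2})\qquad\text{as }z\to0 .
\end{equation}
Moreover, $G=1_I(t)\phi^2$ satisfies $\|G\|_*<\infty$.
\end{lemma}

\begin{proof}
The nonlinearity is in $L^{4/3}L^2$. Hence mass is conserved and $\phi$ is locally in $\cS$. Let $\phi'$ be another solution with no larger $L^4L^6$ norm, on an interval starting at $0$. The difference of the nonlinearities is bounded in $\cS'$ by $C(\|\phi\|_{L^4L^6}^2+\|\phi'\|_{L^4L^6}^2)\|\phi-\phi'\|_\cS$. Dividing the interval into pieces on which these norms are small, we obtain
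\begin{equation}\label{stab}
\|\phi-\phi'\|_\cS+\|\phi^2-\phi'^2\|_{L^2L^2}\ls\|\phi(0)-\phi'(0)\|_2 .
\end{equation}
Taking $\phi'=0$ gives $\phi\in\cS(I)$ and $G\in L^2L^2$. Taking a spatial translate gives \eqref{mod} and
\[
\int\|G(t,x+z)-G(t,x)\|_{L^2L^2}^2\frac{dz}{|z|^4}\ls\|\phi_0\|_{\dot H^{1/2}}^2 .
\]
Thus $G\in L^2H^{1/2}$. Finally take $\phi'=\phi(\cdot+r)$ with $r\in I$. We have
\[
\frac{\|\phi(r)-\phi_0\|_2}{r^{3/4}}\le\frac{\|(e^{ir\Delta}-1)\phi_0\|_2}{r^{3/4}}+g\int_0^r\frac{\|\phi(t)\|_6^3}{(r-t)^{3/4}}\,dt .
\]
Both terms are in $L^2(dr)$, the first by Plancherel and the second by the Hardy--Littlewood--Sobolev inequality. By \eqref{stab}, $\phi^2\in H^{1/4}(I;L^2)$. Extension by zero preserves $H^{1/4}$, so $\|G\|_*<\infty$.
\end{proof}

Define the time-dependent kernels
\begin{align*}
h_N(x,y)&=(w_N*|\phi|^2)(x)\delta(x-y)+w_N(z)\phi(x)\bar\phi(y),\\
\kappa_N(x,y)&=w_N(z)\phi(X)^2 .
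\end{align*}
For fixed $N$, the operator $h_N$ is bounded and self-adjoint, and the Hilbert--Schmidt norm of $\kappa_N$ is locally integrable in time. Let $u_N(t)$ be the propagator of $-\Delta+h_N$, and $u(t)$ that of $-\Delta+2g|\phi|^2$. Write the solution of
\begin{equation}\label{linN}
i\partial_tv=(-\Delta+h_N)v+\kappa_N\bar v
\end{equation}
as $\ch_N(t)v(0)+\sh_N(t)\overline{v(0)}$. The pair functions are
\[
p_N=\ch_Nu_N^*-1,\qquad k_N=\sh_Nu_N^T .
\]
They vanish at $t=0$ and satisfy
\begin{equation}\label{pk}
\begin{aligned}
\bS k_N&=\kappa_N+h_N\circ k_N+k_N\circ\bar h_N+\kappa_N\circ\bar p_N,\\
\bS_\pm p_N&=h_N\circ p_N-p_N\circ h_N+\kappa_N\circ\bar k_N .
\end{aligned}
\end{equation}
In particular they are Hilbert--Schmidt. We will also need the two error terms
\begin{align*}
e_N(t,x)&=\int w_N(z)\phi(x-z/2)^2\bar\phi(x-z)\,dz-g|\phi|^2\phi(x),\\
r_N(t,x,y)&=\sigma(z)\Big[k_N(y,x)+N\big(\phi(x)\phi(y)-f_N(z)\phi(X)^2\big)\Big].
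\end{align*}

\begin{proposition}\label{pair}
The kernels $p_N,k_N$ converge in $\cS(I)$ to limits $p,k$, and $u_Nv\to uv$ in $\cS(I)$ for each $v\in L^2$. The solution operators of \eqref{lin} are $\ch=(1+p)u$ and $\sh=k\bar u$. Furthermore,
\begin{equation}\label{small}
\sqrt N\|e_N\|_{\cS'(I)}+\|r_N\|_{L^2(I;L^2)}\to0 .
\end{equation}
\end{proposition}

\begin{proof}
The operators $h_N$ and $\kappa_N$ are averages of translations composed with multiplication by two translates of $\phi$ or $\bar\phi$. Acting in either variable of a kernel, they map $\cS(J)$ to $\cS'(J)$ with norm at most $C\|\phi\|_{L^4(J;L^6)}^2$. By continuity of translations they converge strongly, as such maps, to $2g|\phi|^2$ and $g\phi^2$.

Write \eqref{pk} as an integral equation with inhomogeneous term $(0,k_N^0)$, where $k_N^0$ is given by Theorem \ref{diag} with $G=1_I\phi^2$. Lemma \ref{free} and a subdivision of $I$ that does not depend on $N$ show that the solution operators are uniformly bounded on $\cS(I)$. They therefore converge strongly. Since $k_N^0$ converges in $\cS$ by Theorem \ref{diag} and Lemma \ref{cond}, so do $p_N$ and $k_N$. The same argument shows that $u_Nv\to uv$, and that solutions of \eqref{linN} converge to those of \eqref{lin}. This identifies $\ch$ and $\sh$.

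By H\"older's inequality and \eqref{mod},
\[
\|e_N\|_{\cS'}=o(N^{-1/2}),\qquad \big\|N\sigma\big(\phi(x)\phi(y)-\phi(X)^2\big)\big\|_{L^2L^2}=o(1).
\]
In view of \eqref{diag2}, it remains to show that $\sigma(k_N-k_N^0)\to0$ in $L^2L^2$. The source $\bS(k_N-k_N^0)$ converges in $\cS'$. By Lemma \ref{free}, $|z|^{-1}(k_N-k_N^0)$ converges in $L^2L^2$. Since $\sigma\ls|z|^{-1}1_{|z|\le C/N}$, the claim follows.
\end{proof}

\section{Estimates for the fluctuation hierarchy}

We first derive the equation for the fluctuations. Let $\cK=d\Gamma(-\Delta)$, where $\Gamma$ and $d\Gamma$ denote second quantization. Then $H_N=\cK+\cA^*\cA$, where
\[
\cA\xi=\sigma(x-y)a_xa_y\xi\in L^2(\R^6;\cF).
\]
Put $W_t=W(\sqrt N\phi(t))$. We have $W_t^*\cA W_t=\cA_0+\cB_0$, where
\begin{gather*}
\cA_0=N\sigma f_N\phi(X)^2,\qquad \cC_0=\sqrt N\sigma\big(\phi(x)a_y+\phi(y)a_x\big),\\
\cB_0=\cA+\cC_0+N\sigma\big(\phi(x)\phi(y)-f_N\phi(X)^2\big).
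\end{gather*}
This is a way of completing the square, a device familiar from the ground state problem \cite{BFS}. By \eqref{scat},
\begin{gather*}
\cA^*\cA_0=\tfrac12\int\kappa_N(x,y)a_x^*a_y^*\,dx\,dy,\qquad \cC_0^*f_N\cC_0=d\Gamma(h_N),\\
\cC_0^*\cA_0=\sqrt Na^*\big(e_N+g|\phi|^2\phi\big).
\end{gather*}
Using \eqref{GP}, we obtain, up to a real function of time,
\begin{equation}\label{conj}
W_t^*(i\partial_t-H_N)W_t=i\partial_t-\mathbb H_N-\cB_0^*\cB_0+\cC_0^*f_N\cC_0-\sqrt N\big(a^*(e_N)+a(e_N)\big),
\end{equation}
where $\mathbb H_N=\cK+d\Gamma(h_N)+\cA^*\cA_0+\cA_0^*\cA$.

The quadratic operator $\mathbb H_N$ generates a unitary propagator $U_N(t)$, constructed by the Dyson series as in \cite{GV}. It satisfies $U_N^*aU_N=\ch_Na+\sh_Na^*$. Set $\cT_N=U_N\Gamma(u_N)^*$. Then
\[
b_x:=\cT_N^*a_x\cT_N=a_x+d_x,\qquad d_x=\int\big(p_N(x,y)a_y+k_N(x,y)a_y^*\big)\,dy .
\]
We recall that a Bogoliubov unitary and its inverse are bounded on each $D(\cN^m)$, with a bound depending only on $m$ and on the Hilbert--Schmidt norm of the coefficient of $a^*$ (see \cite{BPPS}). For $\cT_N(t)$ these bounds are uniform in $N$ and $t$, by Proposition \ref{pair}.

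Now conjugate \eqref{conj} by $\cT_N$, and use $[a_x,d_y]=k_N(y,x)$. We find a real function $\vartheta_N(t)$, with $\vartheta_N(0)=0$, such that $\mathcal W_N=e^{i\vartheta_N}W_t\cT_N$ transforms $i\partial_t-H_N$ into
\begin{equation}\label{M}
\cM=i\partial_t-\cK-d\Gamma(h_N)-\cB^*\cB+\cC^*f_N\cC-\cL .
\end{equation}
Here $\cB=\cA+\cC+\cE$, and
\begin{gather*}
\cC=\sqrt N\sigma\big(\phi(x)b_y+\phi(y)b_x\big),\qquad \cE=\sigma(d_xa_y+d_ya_x+d_xd_y)+r_N,\\
\cL=\sqrt N\big(a^*(e_N)+a(e_N)\big).
\end{gather*}

These computations are to be read in the interaction picture of $\cK$, on $\bigcap_mD(\cN^m)$. They are legitimate for our rough $\phi$. Indeed, $e^{-it\Delta}\phi(t)$ is locally absolutely continuous in $L^2$. Also, for fixed $N$, all the terms other than $i\partial_t-\cK$ are bounded by powers of $\cN+1$, with coefficients locally integrable in time.

For any $\Psi_N\in\cF$, define
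\[
\zeta(t)=\mathcal W_N(t)^*e^{-itH_N}\Psi_N .
\]
If $\eta(t)$ has a bounded number of particles and $e^{it\cK}\eta$ is locally absolutely continuous, then
\begin{equation}\label{weak}
\la\eta(t),\zeta(t)\ra-\la\eta(0),\zeta(0)\ra=i\int_0^t\la\cM\eta,\zeta\ra\,dt' .
\end{equation}
Thus the $n$-particle components $\zeta_n$ solve $\cM\zeta=0$ in the Duhamel sense. The equation for $\zeta_n$ involves only the $\zeta_m$ with $|m-n|\le4$.

To estimate the coupling, put
\begin{gather*}
\mu_N(t,x)=\|p_N(t,x,\cdot)\|_2+\|k_N(t,x,\cdot)\|_2,\\
\Theta(J)=\|\phi\|_{L^4(J;L^6)}+\|\mu_N\|_{L^4(J;L^3)}+\|r_N\|_{L^2(J;L^2)}+\sqrt N\|e_N\|_{\cS'(J)} .
\end{gather*}
By Proposition \ref{pair}, $\Theta(I)\ls1$ and $\mu_N$ converges in $L^4L^3$.

\begin{lemma}\label{coupling}
Let $\xi(t)$ have $n$ particles, and let $\eta(t)$ have a fixed number of particles. With $L^2(J)=L^2(J\times\R^6;\cF)$, we have $\|\cA\xi\|_{L^2(J)}\le n\|\xi\|_{\cX(J)}$ and
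\begin{gather*}
\|\cC\xi\|_{L^2(J)}+\|\cE\xi\|_{L^2(J)}\ls(n+1)\Theta(J)\|\xi\|_{\cS(J)},\\
\int_J\big(|\la\eta,d\Gamma(h_N)\xi\ra|+|\la\eta,\cL\xi\ra|\big)\,dt\ls(n+1)\Theta(J)\|\eta\|_{\cS(J)}\|\xi\|_{\cS(J)} .
\end{gather*}
In the bounds for $\cE$ and $\cL$, the factor $\Theta(J)$ may be replaced by $o(1)$.
\end{lemma}

\begin{proof}
We have $\|a_x\xi\|=\sqrt n\|\xi(x,\cdot)\|_2$ and $\|d_x\xi'\|\le\mu_N(x)\|(\cN+1)^{1/2}\xi'\|$ for every $\xi'$. Hence $\|a_y\xi\|$ and $\|d_y\xi\|$ have $L^4_tL^3_y$ norms at most $C(n+1)^{1/2}\|\xi\|_\cS$. Apply Lemma \ref{young} with $\mu=\sqrt N|\phi|$ for $\cC$, and with $\mu=\mu_N$ for $\cE$. The term with $h_N$ was estimated in the proof of Proposition \ref{pair}. For $\cL$, use
\[
|\la\eta,a(e_N)\xi\ra|\le\|\eta\|\int|e_N(x)|\,\|a_x\xi\|\,dx
\]
and the same bound with $\eta$ and $\xi$ exchanged. The last claim follows from Lemma \ref{young} and \eqref{small}.
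\end{proof}

We can now close the hierarchy. The only information needed on the exact solution is the following bound, which will come from unitarity:
\begin{equation}\label{unit}
\sup_{t\in I}\|\zeta_n(t)\|\le C_0(n+1)^{1/2}\qquad\text{for all }n\text{ and }N .
\end{equation}

\begin{theorem}\label{apriori}
If \eqref{unit} holds, then $\|\zeta_n\|_{\cX(I)}\le e^{C(n+1)^5}$ for all $n$, with $C$ independent of $n$ and $N$.
\end{theorem}

\begin{proof}
It suffices to work on a bounded interval $I'\subset I$, with constants independent of $I'$. We write $K_n$ for quantities of the form $e^{C(n+1)^5}$. For $J\subset I'$, set
\[
\Sigma_n(J)=\sum_{m\le n}\int_J\Big(\|\sigma_{12}\zeta_m\|_2^2+\|\zeta_m\|_{L^3_{x_1}L^2}^4\Big)\,dt,\qquad \Sigma_n=1+\Sigma_n(I'),
\]
omitting the undefined terms for $m=0,1$. For fixed $N$, the source $(i\partial_t-\cK)\zeta_n$ is in $L^1(I';L^2)$, with norm polynomial in $n$. Lemma \ref{free} and \eqref{unit} thus give the crude bound
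\begin{equation}\label{crude}
\Sigma_n\le C(N,I')(n+1)^C .
\end{equation}

Write the equation as $(i\partial_t-H_N)\zeta=\mathcal R\zeta$, where
\[
\mathcal R=\cB^*\cB-\cA^*\cA+d\Gamma(h_N)-\cC^*f_N\cC+\cL .
\]
By Lemma \ref{coupling}, for every $n$-particle function $\eta$,
\[
\Big|\int_J\la\eta,\mathcal R\zeta\ra\,dt\Big|\ls(n+1)^2\Theta(J)\|\eta\|_{\cX(J)}\sum_{m\le n+4}\|\zeta_m\|_{\cX(J)} .
\]
Pair $\zeta_n$ with a source $F+\sigma_{12}Q$. Let $\eta$ be the symmetrization of the backward solution of $(i\partial_t-H_N)\eta=F+\sigma_{12}Q$ with zero final data. Theorem \ref{nbody}, duality and \eqref{unit} give
\begin{equation}\label{local}
\|\zeta_n\|_{\cX(J)}\le K_n\Big(1+\Theta(J)\sum_{m\le n+4}\|\zeta_m\|_{\cX(J)}\Big).
\end{equation}

Fix $n$ and let $\delta=\Sigma_{n+4}^{-1/6}\le1$. Divide $I'$ into intervals $J$ on which
\[
\Theta(J)\le\delta,\qquad \Sigma_{n+4}(J)\le\delta^{-2}.
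\]
The time exponents in $\Theta$ are at most $4$, and $\delta^2\Sigma_{n+4}=\delta^{-4}$. Hence $O(\delta^{-4})$ intervals suffice. On each of them, by \eqref{unit},
\[
\|\zeta_m\|_{\cX(J)}\ls(m+1)^{1/2}+\delta^{-1}\qquad\text{for }m\le n+4 .
\]
Inserting this in \eqref{local}, for all indices up to $n$, gives $\Sigma_n(J)\le K_n$. Summing over the intervals,
\[
\Sigma_n\le K_n\delta^{-4}=K_n\Sigma_{n+4}^{2/3}.
\]
After $L$ iterations,
\[
\log\Sigma_n\le C\sum_{j<L}(2/3)^j(n+4j+1)^5+(2/3)^L\log\Sigma_{n+4L}.
\]
Let $L\to\infty$ with $N$ and $I'$ fixed. The last term tends to zero by \eqref{crude}, and the sum is $O((n+1)^5)$.
\end{proof}

The next lemma is the step at which the scattering length emerges in the interaction between the excitations and the condensate. For $Z\in L^2(I\times\R^3;\cF)$, put $\cJ Z=\sqrt N\sigma(z)Z(t,X)$. The map $\cJ$ is bounded into $L^2(I)$, uniformly in $N$.

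\begin{lemma}\label{corrector}
Assume \eqref{unit}, and let $Z$ have a bounded number of particles. Then
\[
\sup_{t\in I}\Big|\int_0^t\big\la\cJ Z,\cA\zeta+\omega_N\cC\zeta\big\ra\,dt'\Big|\to0 .
\]
\end{lemma}

\begin{proof}
By Theorem \ref{apriori} and Lemma \ref{coupling}, each sector of $\cA\zeta$ and $\cC\zeta$ is bounded in $L^2(I)$. The family $\{1_{[0,t]}Z\}_{t\in I}$ is precompact in $L^2$. It therefore suffices to treat the integral over $I$, for an $n$-particle $Z$ that is smooth and compactly supported in all variables, with time support in the interior of $I$.

Let $\chi_0\in C_c^\infty(\R^3)$ be even and equal to $1$ near $0$, and set
\[
\eta(t)=\sqrt N\int\omega_N(z)\chi_0(z)\,a_x^*a_y^*Z(t,X)\,dx\,dy .
\]
Since $\omega_N\ls(N|z|)^{-1}$, we have $\|\eta\|_\cS=O(N^{-1/2})$. Here and below the constants depend on $Z$. By \eqref{scat},
\[
(i\partial_t-\cK)\eta=-2\cA^*f_N\cJ Z+O(N^{-1/2})\qquad\text{in }L^1L^2 .
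\]
Moreover,
\[
\cA\eta=2\omega_N\cJ Z+O(N^{-1})\qquad\text{in }L^2(I).
\]
Indeed, the main term arises when $\cA$ annihilates the two particles just created. In every other term $\sigma$ and $\omega_N\chi_0$ depend on different pairs, so its norm is at most $C\sqrt N\|\sigma\|_2\|\omega_N\chi_0\|_2=O(N^{-1})$.

Insert $\eta$ in \eqref{weak}. By Lemma \ref{coupling} and Theorem \ref{apriori}, the terms containing $\cC\eta$, $\cE\eta$, $d\Gamma(h_N)\eta$, $\cL\eta$ or $\cE\zeta$ tend to zero. What is left is
\[
\int_I\Big(\la f_N\cJ Z,\cA\zeta\ra+\la\omega_N\cJ Z,\cA\zeta+\cC\zeta\ra\Big)\,dt\to0 .
\]
Since $f_N+\omega_N=1$, this is the claim.
\end{proof}

\begin{proposition}\label{limit}
Assume \eqref{unit}, and let $\chi=v^{\otimes n}$ with $v\in L^2$ and $n\ge0$. Then
\[
\sup_{t\in I}\big|\la\Gamma(u_N(t))\chi,\zeta(t)\ra-\la\chi,\zeta(0)\ra\big|\to0 .
\]
\end{proposition}

\begin{proof}
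Use \eqref{weak} with $\eta=(u_Nv)^{\otimes n}$, which is annihilated by $i\partial_t-\cK-d\Gamma(h_N)$. Since $u_Nv$ converges in $\cS$, Lemma \ref{young} gives $\cA\eta\to0$ in $L^2(I)$. By Lemma \ref{coupling} and Theorem \ref{apriori}, the terms with $\cE$ and $\cL$ also tend to zero. Hence, uniformly in $t$,
\[
\int_0^t\la\cM\eta,\zeta\ra\,dt'=-\int_0^t\la\cC\eta,\cA\zeta+\omega_N\cC\zeta\ra\,dt'+o(1).
\]
By Proposition \ref{pair}, $b_x\eta$ converges in $L^4_tL^3_x\cF$ to some $B(t,x)$ with at most $n+1$ particles. Put $Z=2\phi B\in L^2(I\times\R^3;\cF)$. Continuity of translations in $L^4L^6$ and $L^4L^3$ gives $\cC\eta-\cJ Z\to0$ in $L^2(I)$. Lemma \ref{corrector} finishes the proof.
\end{proof}

\section{Proof of the main results}

We first pass to the limit in the Bogoliubov transformation.

\begin{lemma}\label{bog}
There are real phases $\alpha_N(t)$ such that, for every $\chi=v^{\otimes n}$,
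\[
\sup_{t\in I}\big\|(\cN+1)^{1/2}\big(U_N(t)\chi-e^{i\alpha_N(t)}\cU(t)\chi\big)\big\|\to0 .
\]
\end{lemma}

\begin{proof}
The canonical relations for $(1+p_N,k_N)$ pass to the limit. By Proposition \ref{pair} and Shale's theorem, $\cU=\cT\,\Gamma(u)$, where $\cT^*a\cT=(1+p)a+ka^*$. The unitary $\cT'=\cT^*\cT_N$ then satisfies $\cT'^*a\cT'=(1+p')a+k'a^*$, with $\|p'\|_2+\|k'\|_2\to0$ uniformly in $t$.

In particular $\|\cN^{1/2}\cT'\Omega\|=\|k'\|_2\to0$, so $\cT'\Omega-e^{i\alpha_N}\Omega\to0$ for suitable phases. By the uniform moment bounds and interpolation, this convergence holds in every $D(\cN^m)$. Also, $\cT'a^*(v')\cT'^*-a^*(v')$ is a sum of a creation and an annihilation operator whose arguments have norm $o(1)\|v'\|_2$. Applying this $n$ times with $v'=u_N(t)v$, we get
\[
\cT'(u_Nv)^{\otimes n}-e^{i\alpha_N}(u_Nv)^{\otimes n}\to0\qquad\text{in }D(\cN^{1/2}),
\]
uniformly in $t$. Now apply $\cT$, and use that $u_Nv\to uv$ in $L^\infty L^2$.
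\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For any sequence of unit vectors $\Psi_N\in\cF$, \eqref{unit} holds by unitarity. For $\chi=v^{\otimes n}$, Proposition \ref{limit} says that
\begin{equation}\label{dual}
\sup_{t\in I}\Big|\Big\la e^{i\vartheta_N(t)}e^{itH_N}W_tU_N(t)\chi-W_0\chi,\ \Psi_N\Big\ra\Big|\to0 .
\end{equation}
As $\Psi_N$ is arbitrary, the vector on the left tends to zero in norm, uniformly in $t$. Lemma \ref{bog} gives the theorem for such $\chi$, with $\theta_N=\vartheta_N+\alpha_N$. These vectors span a dense subspace of $\cF$.
\end{proof}

To fix the number of particles we use the following estimate. It is a form of the argument in \cite{RS,CLS}.

\begin{lemma}\label{proj}
If $\|\phi\|_2=1$, then $\|\Pi_N(\phi)\xi\|\ls\|(\cN+1)^{1/2}\xi\|$.
\end{lemma}

\begin{proof}
Let $\Psi=W(\sqrt N\phi)\xi$ and $b=a(\phi)-\sqrt N$. Then $\|b\Psi\|$ and $\|b^*\Psi\|$ are at most $\|(\cN+1)^{1/2}\xi\|$. Since $P_Na(\phi)=[1_{\cN\le N},b]$,
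\[
\sqrt N\|P_N\Psi\|^2=\la\Psi,[1_{\cN\le N},b]\Psi\ra-\la P_N\Psi,b\Psi\ra\le3\|\xi\|\,\|(\cN+1)^{1/2}\xi\| .
\]
Finally, $d_N^2\ls\sqrt N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $\Psi_N=d_N\psi_N$, where $\psi_N$ is any unit vector with $N$ particles. The evolution preserves the number of particles, so the adjoint form of Lemma \ref{proj} gives
\[
\|(\cN+1)^{-1/2}W_t^*e^{-itH_N}\Psi_N\|\ls1 .
\]
Since $\cT_N$ is uniformly bounded on $D(\cN^{1/2})$, \eqref{unit} holds. Hence so does \eqref{dual}. Taking the supremum over $\psi_N$, we obtain
\[
\sup_{t\in I}\big\|e^{i\vartheta_N(t)}\Pi_N(\phi(t))U_N(t)\chi-e^{-itH_N}\Pi_N(\phi_0)\chi\big\|\to0
\]
for $\chi=v^{\otimes n}$. Lemmas \ref{bog} and \ref{proj}, together with density in $D(\cN^{1/2})$, complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
If $\chi_n$ has $n$ particles, all orthogonal to $\phi_0$, then
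\[
\Pi_N(\phi_0)\chi_n=\Big(\frac{N!}{N^n(N-n)!}\Big)^{1/2}\frac{a^*(\phi_0)^{N-n}}{\sqrt{(N-n)!}}\,\chi_n,
\]
and the first factor tends to $1$. Up to an error whose norm is arbitrarily small for large $N$, we may thus replace $\psi_N(0)$ by $\Pi_N(\phi_0)\chi$, with $\chi$ having finitely many sectors.

Let $q_t=1-|\phi(t)\ra\la\phi(t)|$. The operator $d\Gamma(q_t)\le\cN$ commutes with $\cN$ and with $W_t$. By Lemma \ref{proj},
\[
\|d\Gamma(q_t)^{1/2}\Pi_N(\phi(t))\cU(t)\chi\|\ls\|(\cN+1)\cU(t)\chi\|\le C_\chi .
\]
Theorem \ref{main2} now shows that $\|q_t^{(1)}\psi_N(t)\|\to0$ uniformly in $t$, where $q_t^{(1)}$ acts on the first particle. The trace norm in the statement is at most $C\sqrt j$ times this quantity.
\end{proof}

\section{Remarks on the rate of convergence and on the potential}

The convergence in Theorem \ref{main1} is not uniform on any ball about the origin in $H^{1/2}$, unless $V=0$. To see this, let $\psi$ be a small Gaussian, and take $\chi=\Omega$ and $\phi_0=N\psi(N\cdot)$. These data are small in $H^{1/2}$, uniformly in $N$. By dilation, the error on $[0,\infty)$, minimized over phases, equals the error for $N=1$.

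That error is not zero. Otherwise, since $\cU(t)\Omega$ has only even sectors, the expectation of $a_x$ in the state $e^{-itH_1}W(\psi)\Omega$ would be $\phi(t,x)$. Differentiating at $t=0$ would give $V*|\psi|^2=g|\psi|^2$. Then $\hat V$ would be constant, which forces $V=0$.

Finally, the smoothness and monotonicity of $V$ were needed only for Theorem \ref{nbody}. We do not know whether that theorem holds, with a comparable dependence on $n$, for all bounded nonnegative potentials of compact support. If it does, the main results extend to all such radial potentials.

\end{document}
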